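\documentclass[11pt, twoside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm i}
\newcommand{\tb}{\mathtt b}
\newcommand{\tw}{\mathtt w}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\oRe}{\operatorname{Re}}
\newcommand{\oIm}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
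\newtheorem{remark}{Remark}[section]

\title{Rough and Smooth Phases of Quasi-Periodic Dimer Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The phases of a doubly periodic dimer model are read off from its spectral curve. We determine the phases when periodicity is broken in both directions, by an arbitrary small analytic quasi-periodic modulation with Diophantine frequencies. On any fixed compact set of non-integer interior slopes, every slope outside a set of Hausdorff dimension zero carries a determinantal Gibbs measure with Gaussian free field fluctuations and the universal variance constant $1/\pi^2$. Smooth phases occur only at slopes in the frequency module of the weights, and for a generic modulation they occur at all of these slopes. So the smooth slopes are typically dense, while the rough slopes have full measure. The surface tension satisfies the Monge--Amp\`ere equation of the periodic theory, with one atom for each smooth phase and no other singular part.
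\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dimer Models Without Periodicity}
A \textit{dimer model} chooses a perfect matching of a graph with probability proportional to the product of its edge weights. For doubly periodic weights on a planar bipartite graph, Kenyon, Okounkov and Sheffield \cite{KOS06} found the whole phase diagram. Its parameter is the slope of the height function, which ranges over a lattice polygon. Non-integer slopes in the interior are \textit{rough}: correlations decay polynomially, and the height variance grows like $\pi^{-2}$ times the logarithm of the distance. Only the finitely many integer slopes can be \textit{smooth}, with exponential decay. These phases, and the \textit{surface tension} that enters the variational principle \cite{CKP01}, describe the macroscopic regions of periodically weighted Aztec diamonds \cite{BB23}.

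It is natural to ask how much of this depends on periodicity. Shea \cite{Sh25,Sh26} studied Aztec diamonds in which two periodic weightings meet along a line. Random weights have been studied when they are constant along lines \cite{BPZ25,MT25} and when they are independent Gamma variables \cite{DVP25}. Fock's weights \cite{BCdT23,BdT24,BoBo26,BBG26} are quasi-periodic in both directions, but they are built from the theta function of a compact Riemann surface and have finitely many smooth phases. Each of these works uses translation invariance in one direction or an integrable choice of weights.

Here we consider quasi-periodic weights with no such structure: the modulation is any small analytic function on a torus. The closest earlier result that we know is that of Gallone and Mastropietro \cite{GM24}, who showed by renormalization that a weak Diophantine modulation of the planar Ising model leaves the critical exponents of its energy correlations unchanged. A dimer model has a two-parameter family of critical measures, and a dense subfamily resonates with the modulation. The main task is therefore to control the resonances.

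The results are stated in Section \ref{sec:results}. They follow from a factorization of the Kasteleyn operator, which is stated in Section \ref{sec:kernel} and proved in Section \ref{sec:newton}. Our guide is the theory of one-dimensional quasi-periodic Schr\"odinger operators. From it we take the Newton iteration of Dinaburg and Sinai \cite{DS75}, the gap labels of Johnson and Moser \cite{JM82}, the opening of gaps by Moser and P\"oschel \cite{MP84}, and above all Eliasson's idea \cite{El92} of passing through resonances instead of excluding them. The picture of a resonance opening a handle in the spectral curve of a two-dimensional operator is due to Krichever \cite{Kr89}.

\subsection{The Quasi-Periodic Dimer Model}
Fix a $\Z^2$-periodic planar bipartite graph with bounded faces, whose quotient by $\Z^2$ is finite and has a dimer covering. Label the vertices of each color by $\Z^2\times\{1,\dots,\nu\}$. There are finitely many classes of edges. The edge of class $e$ at $x\in\Z^2$ joins the white vertex $(x,i_e)$ to the black vertex $(x+\mu_e,j_e)$, and we give it the weight
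\begin{equation}\label{eq:weights}
\mathrm{wt}(e,x)=w_e\exp v_e(\theta+\Omega x).
\end{equation}
Here $w_e>0$, $\theta\in\T^d=\R^d/2\pi\Z^d$, $\Omega$ is a real $d\times2$ matrix, and the functions $v_e:\T^d\to\R$ are analytic. For a fixed $\rho_0>0$ we set
$$\|v\|=\sum_e\sum_{n\in\Z^d}|\hat v_e(n)|\,e^{\rho_0|n|}.$$
The \textit{frequencies} of the weights are the points $\fr n=\Omega^Tn\in\T^2$. On $\T^2$, $|\cdot|$ denotes the distance to $0$. We assume that for some $\gamma,\tau>0$,
\begin{equation}\label{eq:dioph}
|\fr n|\geq\gamma|n|^{-\tau}\qquad\text{for all }n\neq0.
\end{equation}
This holds for almost every $\Omega$. The periodic background $w_e$ is arbitrary. It may, for example, be the uniform or the two-periodic weighting of the square lattice.

\subsection{Slopes and the Kasteleyn Operator}
Choose periodic Kasteleyn signs. For a \textit{magnetic field} $B\in\R^2$, define
$$(K_Bf)(x,i)=\sum_{e:\,i_e=i}\pm\,\mathrm{wt}(e,x)\,e^{B\cdot\mu_e}f(x+\mu_e,j_e).$$
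The \textit{slope} of a measure on dimer coverings is $\sum_e\mu_e\,d_e$, where $d_e$ is the spatial average of the probabilities of the edges of class $e$. Up to a rotation by a right angle and a shift, this is the mean gradient of the height function. Write $s^\perp=(-s_2,s_1)$.

For $v=0$, $K_B$ is a Fourier multiplier with a $\nu\times\nu$ symbol $K_B^0(p)$, $p\in\T^2$. Its determinant is a Laurent polynomial in $e^{B_1+\im p_1}$ and $e^{B_2+\im p_2}$. Let $\mathcal N$ be its Newton polygon, and let $F^0(B)$ be the mean of $\log|\det K^0_B|$ over $\T^2$. We use the following consequence of the Harnack property of the spectral curve.

\begin{theorem*}[\cite{KOS06,KO06}]
For $s\in\operatorname{int}\mathcal N\setminus\Z^2$ there is a unique $B=B^0(s)$ with $\nabla F^0(B)=s$, and it depends continuously on $s$. For this $B$, the function $\det K^0_B(p)$ has exactly two zeros $\pm k$, and its differential at each is an isomorphism $\R^2\to\C$.
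\end{theorem*}

We let $k=k(s)$ be the zero at which the differential preserves orientation. Counting the winding of $\det K_B^0$ along coordinate circles gives $k(s)\equiv\pi s^\perp \bmod \pi\Z^2$. Thus $2k=2\pi s^\perp$ in $\T^2$. Define
\begin{align*}
\cM&=\{s:\ 2\pi s^\perp=\fr n\text{ for some }n\in\Z^d\},\\
\cL&=\{s:\ |2\pi s^\perp-\fr n|\leq e^{-|n|^{1/3}}\text{ for infinitely many }n\}.
\end{align*}
We call $\cM$ the \textit{frequency module}. It is countable, and for almost every $\Omega$ it is dense. Let $\cE$ be the union of $\cL$ and the countable set of slopes whose two coordinates both lie in the rational span of $1$ and the entries of $\Omega/2\pi$. Then $\cE$ contains $\cM$, depends only on $\Omega$, and has Hausdorff dimension zero.

Call a sequence of integers $L\to\infty$ \textit{admissible} if there are matrices $\Omega_L$ with entries in $\frac{2\pi}L\Z$ such that $L|\Omega-\Omega_L|\to0$. Such sequences exist by Dirichlet's theorem. Replacing $\Omega$ by $\Omega_L$ gives a dimer model on the $L\times L$ torus. Let $Z_L(B)$ be its partition function with the weights multiplied by $e^{B\cdot\mu_e}$. The functions $L^{-2}\log Z_L(B)$ are convex, locally bounded and uniformly Lipschitz. Let $F$ be any of their limits along an admissible sequence. The \textit{surface tension} is
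$$\sigma(s)=\sup_B\big(s\cdot B-F(B)\big).$$

\section{Summary of Results}\label{sec:results}
Throughout, $S$ is a compact subset of $\operatorname{int}\mathcal N\setminus\Z^2$, and $\|v\|<\eps_0$. The constant $\eps_0>0$ depends only on the graph, the $w_e$, $S$, $d$, $\rho_0$, $\gamma$ and $\tau$. In particular, it does not depend on any arithmetic property of the slope.

\subsection{The Correlation Kernel of the Rough Phase}

\begin{theorem}\label{thm:rough}
Let $s\in S\setminus\cE$ and $k=k(s)$. There are $B\in\R^2$, a real linear isomorphism $\phi:\R^2\to\C$, and analytic functions $\Psi,\Psi^*:\T^d\to\C^\nu$ such that the following holds for every $\theta$.
\begin{enumerate}
\item There is a Gibbs measure of slope $s$ for the weights \eqref{eq:weights}, which is a limit of torus measures. For distinct edges $e_j=\tw_j\tb_j$ it satisfies
\begin{equation}\label{eq:det}
\mathbb P(e_1,\dots,e_r)=\prod_{j=1}^rK_B(e_j)\,\det\big(\KK(\tb_i,\tw_j)\big)_{i,j=1}^r,
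\end{equation}
where $K_B(e)$ is the signed weight of $e$ and $\KK$ is an inverse of $K_B$.
\item For $\tb=(x,i)$ and $\tw=(y,j)$,
\begin{equation}\label{eq:asym}
\KK(\tb,\tw)=\frac1\pi\oRe\frac{e^{\im k\cdot(x-y)}\,\Psi_i(\theta+\Omega x)\,\Psi^*_j(\theta+\Omega y)}{\phi(x-y)}+O(|x-y|^{-2}).
\end{equation}
\item Let $h$ be the centered height function. For distinct points $x_1,y_1,\dots,x_r,y_r\in\R^2$, the moment $\mathbb E\prod_j\big(h(Nx_j)-h(Ny_j)\big)$ converges, as $N\to\infty$, to the corresponding moment of the Gaussian free field with covariance $-\frac1{2\pi^2}\log|\phi(x-y)|$. Moreover,
$$\operatorname{Var}\big(h(x)-h(y)\big)=\Big(\frac1{\pi^2}+o(1)\Big)\log|x-y|\qquad\text{as }|x-y|\to\infty.$$
\end{enumerate}
\end{theorem}

\subsection{Classification of the Smooth Phases}

\begin{definition}
A slope $s$ is \emph{smooth} if, for some $B$ and all $\theta$, the operator $K_B$ has a bounded inverse on $\ell^2$, and the measure given by \eqref{eq:det} with $\KK=K_B^{-1}$ has slope $s$.
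\end{definition}

We check in Sections \ref{sec:torus} and \ref{sec:height} that this formula does give a Gibbs measure, with exponentially decaying correlations and bounded height variance.

\begin{theorem}\label{thm:smooth}
Every smooth slope in $S$ belongs to $\cM$. For $v$ in a dense $G_\delta$ subset of the ball $\|v\|<\eps_0$, every slope in $\cM\cap S$ is smooth.
\end{theorem}

Let $\partial\sigma$ be the subdifferential. The \textit{Monge--Amp\`ere measure} of $\sigma$ gives a Borel set of slopes the area of its image under $\partial\sigma$.

\begin{theorem}\label{thm:MA}
If $s\in S$ is smooth, then $\partial\sigma(s)$ has positive area. At every other $s\in S$, the function $\sigma$ is differentiable. The restriction of its Monge--Amp\`ere measure to $S$ is
\begin{equation}\label{eq:MA}
\pi^2\,ds+\sum_{s\in S\text{ smooth}}\operatorname{Area}\big(\partial\sigma(s)\big)\,\delta_s.
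\end{equation}
\end{theorem}

\subsection{Comparison to the Periodic Model}
For periodic weights, the measure \eqref{eq:MA} has its atoms at integer slopes, and the identity expresses the Harnack property \cite{KOS06,KO06}. Our results say that the phase diagram keeps this form, with $\Z^2$ replaced by $\cM$. The smooth slopes of a typical model are then dense in the interior of $S$. Even so, almost every slope is rough, with the same variance constant as in the periodic case.

\begin{remark}
We do not treat large modulations, or slopes that approach $\Z^2$ or $\partial\mathcal N$, and we do not claim uniqueness of the Gibbs measures. The theorems concern the infinite graph. They suggest that an Aztec diamond with generic weights \eqref{eq:weights} has infinitely many smooth regions, separated by a rough set of positive area, but we do not prove this.
\end{remark}

\section{Derivation of the Correlation Kernel}\label{sec:kernel}
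In this section we state the factorization and deduce part (1) of Theorem \ref{thm:rough}.

\subsection{An Algebra of Quasi-Periodic Operators}
Let $\mathsf e_n$ be multiplication by $e^{\im n\cdot(\theta+\Omega x)}$. We identify a $\nu\times\nu$ matrix function $A(p)$ on $\T^2$ with the multiplier $e^{\im p\cdot x}u\mapsto e^{\im p\cdot x}A(p)u$. Then $A(p)\mathsf e_n=\mathsf e_nA(p+\fr n)$. Let $\A_\rho$ be the Banach algebra of sums
$$A=\sum_{n\in\Z^d}\mathsf e_nA_n(p),\qquad\|A\|_\rho=\sum_ne^{\rho|n|}\sum_{|j|\leq4}\frac{\sup|\partial^jA_n|}{j!}<\infty.$$
The \textit{harmonic} $A_n$ carries the \textit{momentum} $p$ to $p+\fr n$. We call $A$ \textit{real} if its matrix entries are real for all $\theta$, that is, if $A_{-n}(-p)=\overline{A_n(p)}$. The operator $K_B$ is a real element of $\A_{\rho_0}$. If $\nabla$ differentiates each harmonic in $p$, then
\begin{equation}\label{eq:dB}
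\partial_BK_B=-\im\nabla K_B.
\end{equation}

The spatial average of the diagonal of $A$ is $\Tr A=(2\pi)^{-2}\int\operatorname{tr}A_0(p)\,dp$. This is a trace. Define
$$W(A)=-\im\Tr(A^{-1}\nabla A).$$
We use this also when $A^{-1}$ only has integrable harmonics with summable $L^1$ norms. By cyclicity, $W(AA')=W(A)+W(A')$ if one factor is invertible in $\A_\rho$. Since $\Tr(X^j\nabla X)=0$ for $j\geq0$,
\begin{equation}\label{eq:W0}
W(1-X)=0\qquad\text{if }\|X\|_\rho<1\text{ or }X^2=0.
\end{equation}
By \eqref{eq:dB}, the measure \eqref{eq:det} has slope $W(K_B)$.

\subsection{An Intermediate Factorization}
Let $E$ be the projection onto the first coordinate vector $\mathbf e_1\in\C^\nu$. Fix a smooth radial function $\chi$, equal to $1$ for $|q|\leq1$ and to $0$ for $|q|\geq2$, and put
$$\Pi_{c,r}=\Big[\chi\Big(\frac{p-c}r\Big)+\chi\Big(\frac{p+c}r\Big)\Big]E.$$

\begin{definition}\label{def:normal}
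Let $k=k(s)$. A real $D\in\A_\rho$ is a \emph{normal form at $s$} if there are $r>0$, a scalar function $\kappa$, and a real $G\in\A_\rho$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The disks $|p\mp k|\leq3r$ are disjoint, and $DP=PD=\kappa P$ for every multiplier $P=f(p)E$ supported in them.
\item In these disks $\kappa$ vanishes only at $\pm k$, and $\ell=d\kappa(k)$ is an orientation preserving isomorphism $\R^2\to\C$.
\item $GD=DG=1-\Pi_{k,r}$.
\item $W(D)=s$, where $D^{-1}=G+\Pi_{k,r}/\kappa$.
\end{enumerate}
We say that $K_B$ \emph{factors at $s$} if, for some $\rho>0$, there are real invertible $U,V\in\A_\rho$ with $W(U)=W(V)=0$ such that $UK_BV$ is a normal form at $s$.
\end{definition}

\begin{proposition}\label{prop:factor}
For every $s\in S\setminus(\cM\cup\cL)$ there is a field $B$ such that $K_B$ factors at $s$.
\end{proposition}

The proof is deferred to Section \ref{sec:newton}. Given a factorization, we define the correlation kernel by
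\begin{equation}\label{eq:kernel}
\KK=V\big(G+\Pi_{k,r}/\kappa\big)U.
\end{equation}

\subsection{The Limit of the Torus Measures}\label{sec:torus}

\begin{lemma}\label{lem:torus}
Suppose that $K_B$ factors at $s$. Along any admissible sequence with $\dist(Lk,\pi\Z^2)$ bounded below, the torus measures with field $B$ converge to a Gibbs measure given by \eqref{eq:det} and \eqref{eq:kernel}, and $L^{-2}\nabla\log Z_L(B)\to s$.
\end{lemma}

\begin{proof}
For $A\in\A_\rho$, let $A^L$ be the operator with the same harmonics and with $\Omega_L$ in place of $\Omega$. It acts on functions that are periodic or antiperiodic under each of the two translations by $L$. As the harmonics are Lipschitz and decay exponentially, $A^LA'^L=(AA')^L+o(1/L)$ in operator norm.

Let $Q=G^L+\Pi_{k,r}/\kappa$. All allowed momenta lie in $\frac\pi L\Z^2$, so $\|Q\|=O(L)$. We have $U^LK_B^LV^L=D^L+o(1/L)$ and $D^LQ=1+o(1/L)$. Hence
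$$U^LK^L_BV^LQ=1+T,\qquad\|Tf\|\leq o(1/L)\big(\|Qf\|+\|f\|\big).$$
Thus $\|T\|\to0$ and $(K_B^L)^{-1}=V^LQ(1+T)^{-1}U^L$. The vectors $U^L\delta_\tw$ and $(V^L)^*\delta_\tb$ have bounded Fourier transforms, so their images under $Q$ and $Q^*$ have norm $O(\sqrt{\log L})$. The entries of $(K_B^L)^{-1}$ and $V^LQU^L$ therefore differ by $o(\log L/L)$. The entries of $V^LQU^L$ are Riemann sums, and they converge to those of \eqref{eq:kernel}, uniformly in $\theta$.

By Kasteleyn's formula on the torus (see \cite{Ken97,KOS06}), the probability of a set of edges is a combination of the four expressions \eqref{eq:det} formed with $(K_B^L)^{-1}$. The coefficients are $\pm\det K_B^L/2Z_L$. They are bounded by $\frac12$ and sum to $1$. So the probabilities converge, uniformly in $\theta$. The limit is a Gibbs measure, because the weights converge locally. Finally, $L^{-2}\nabla\log Z_L(B)$ is the slope of the torus measure. The points $\theta+\Omega_Lx$ become equidistributed, so this slope tends to $W(K_B)=s$.
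\end{proof}

If $s\notin\cE$, then some coordinate $k_l$ lies outside the rational span of $2\pi$ and the entries of $\Omega$. Kronecker's theorem gives an admissible sequence with $Lk_l\to\pi/2 \bmod 2\pi$. Part (1) of Theorem \ref{thm:rough} follows.

Suppose instead that $K_B$ has a bounded inverse for every $\theta$. By a Neumann series, this persists for nearby $B$ and for $\theta$ in a complex neighborhood of $\T^d$. Changing $B$ conjugates $K_B$ by an exponential. So $K_B^{-1}$ decays exponentially and lies in some $\A_\rho$. The proof of Lemma \ref{lem:torus} then applies along every admissible sequence, with $U=V=1$ and $Q=(K_B^{-1})^L$. By \eqref{eq:W0}, the slope $W(K_B)$ is locally constant in $(B,v)$. This proves the following.

\begin{lemma}\label{lem:open}
If $s$ is smooth, then $\partial\sigma(s)$ contains a disk. The set of $v$ for which a given slope is smooth is open.
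\end{lemma}

\section{Local Asymptotics of the Model}
We now prove parts (2) and (3) of Theorem \ref{thm:rough}.

\subsection{Asymptotics of the Kernel}
Write $\ell(q)=\ell_1q_1+\ell_2q_2$ and set $\phi(x)=\ell_1x_2-\ell_2x_1$. The inverse Fourier transform of $1/\ell$ is $1/(2\pi\phi)$, as one sees by a linear change of variables in the Cauchy kernel. We claim that
\begin{equation}\label{eq:cauchy}
\frac1{(2\pi)^2}\int\frac{\chi(q/r)\,e^{\im q\cdot x}}{\kappa(k+q)}\,dq=\frac1{2\pi\phi(x)}+O(|x|^{-2}).
\end{equation}
Indeed, the transform of $(1-\chi(q/r))/\ell$ decays rapidly. The derivatives of order $j\leq3$ of $1/\kappa(k+q)-1/\ell(q)$ are $O(|q|^{-j})$. So in a smooth dyadic partition, the shell $|q|\sim2^{-j}$ contributes $O\big(2^{-2j}\min(1,2^{3j}|x|^{-3})\big)$ to the transform of this difference. Summing over $j$ gives \eqref{eq:cauchy}.

Define
\begin{equation}\label{eq:psi}
\psi=V(e^{\im k\cdot x}\mathbf e_1)=e^{\im k\cdot x}\Psi(\theta+\Omega x),\qquad\psi^*=U^T(e^{-\im k\cdot x}\mathbf e_1)=e^{-\im k\cdot x}\Psi^*(\theta+\Omega x).
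\end{equation}
The matrix entries of an element of $\A_\rho$ are $O((1+|x-y|)^{-4})$, so they have summable first moments. Inserting \eqref{eq:cauchy}, and its conjugate from $-k$, into \eqref{eq:kernel} gives \eqref{eq:asym}.

\subsection{Height Fluctuations}\label{sec:height}
We follow Kenyon's computation \cite{Ken01}. Since $\kappa(k)=0$, we have $K_B\psi=0$ and $K_B^T\psi^*=0$. As $K_B$ is real, both
$$J(\tw\tb)=\psi^*(\tw)K_B(\tw\tb)\psi(\tb)\qquad\text{and}\qquad J'(\tw\tb)=\psi^*(\tw)K_B(\tw\tb)\overline{\psi(\tb)}$$
are divergence-free flows. They are almost periodic. Hence their potentials on the faces are linear up to errors $o(|x-y|)$, uniformly in the faces $x,y$, and the linear parts are determined by the spatial means of the flows.

The mean of $J'$ is zero, because $2k$ is not a frequency. For $J$ we use the following consequence of \eqref{eq:dB}, in which $A=UK_BV$:
\begin{equation}\label{eq:ward}
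U(\partial_BK_B)V=-\im\big(\nabla A-(\nabla U)U^{-1}A-AV^{-1}\nabla V\big).
\end{equation}
Take the $(1,1)$ entry of the zeroth harmonic at $p=k$. The left side gives the mean current of $J$, and the right side gives $-\im(\ell_1,\ell_2)$. So the flux of $J$ across a path from $x$ to $y$ is $\pm\im\phi(y-x)+o(|x-y|)$, with a sign fixed by the orientation convention.

A height increment is a signed count of the dimers that cross a dual path. By \eqref{eq:det}, the joint cumulant of $r\geq2$ distinct edges is
$$(-1)^{r-1}\sum_{\varpi}\prod_{j=1}^rK_B(e_j)\,\KK(\tb_j,\tw_{\varpi(j)}),$$
where $\varpi$ runs over the $r$-cycles. Join $Ny_j$ to $Nx_j$ by dilates of disjoint polygonal paths, and insert \eqref{eq:asym}. The error terms contribute $O(1/N)$. In each remaining term, every edge carries one of $J,\bar J,J',\bar J'$. After summation by parts along the paths, the terms that contain $J'$ or $\bar J'$ tend to zero. With $z=\phi(x)$, the cumulant of the increments therefore tends to
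$$(-1)^{r-1}\,2\oRe\Big[\Big(\frac{\pm\im}{2\pi}\Big)^r\int\!\cdots\!\int\sum_\varpi\prod_{j=1}^r\frac{dz_j}{z_j-z_{\varpi(j)}}\Big].$$
For $r\geq3$ the sum over $\varpi$ vanishes identically: as a function of $z_1$, it tends to zero at infinity and has only simple poles, whose residues cancel in pairs. For $r=2$ we obtain
\begin{equation}\label{eq:cov}
-\frac1{2\pi^2}\oRe\iint\frac{dz_1\,dz_2}{(z_1-z_2)^2}.
\end{equation}
These are the cumulants of the stated free field.

For the variance, join $x$ to $y$ by the two halves of the boundary of the square with diagonal $xy$, and sum the covariances of edges on different halves. Pairs of edges within bounded distance of an endpoint contribute $O(1)$. On the dyadic scale $2^j$ around an endpoint, replacing the sum by the integral \eqref{eq:cov} makes an error that tends to zero as $j\to\infty$. The integral, cut off at distance one from the endpoints, is $\pi^{-2}\log|x-y|+O(1)$. This completes the proof of Theorem \ref{thm:rough}, given Proposition \ref{prop:factor}. At a smooth slope, the same sum is bounded.

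\section{The Intermediate Factorization via a Newton Iteration}\label{sec:newton}
A harmonic of the perturbation can be removed unless it connects two zeros of the symbol. It connects $-k$ to $k$ when $2k$ is close to $\fr n$. In that case we keep the harmonic, in a $2\times2$ block, until the remaining error is much smaller than $|2k-\fr n|$. We then diagonalize the block near its zeros. At every step we adjust $B$ so that the zeros stay at $\pm k$.

All fields below lie in a fixed bounded set, and $\|v\|\leq1$. Constants $C$ may depend on the graph, the $w_e$ and $S$. The parameter $\Lambda$ is always large enough to absorb them. The exponents $C_0,C_1,\alpha,\alpha_1$ are absolute.

\subsection{Blocks and Reductions}
Fix $s$ and $k=k(s)$. A \textit{center} is either the point $c=k$ with no label, or a point $c$ near $k$ with a label $n\neq0$ such that $2c=\fr n$. We call these cases \textit{diagonal} and \textit{resonant}, and we set $q_*=k-c$. For $A\in\A_\rho$, let $A_n^{11}$ be the $(1,1)$ entry of $A_n$. The \textit{block} of $A$ is
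$$[A](q)=\begin{pmatrix}A_0^{11}(c+q)&A_n^{11}(-c+q)\\A^{11}_{-n}(c+q)&A_0^{11}(-c+q)\end{pmatrix},$$
where the off-diagonal entries are set to zero in the diagonal case. Conversely, a $2\times2$ matrix function of $q$ with small support (diagonal, in the diagonal case) defines a \textit{block operator}, all of whose other entries and harmonics vanish. Block operators multiply as matrices. If $A$ is real and $M=[A]$, then
\begin{equation}\label{eq:mirror}
M_{22}(q)=\overline{M_{11}(-q)},\qquad M_{21}(q)=\overline{M_{12}(-q)}.
\end{equation}

We need a well-conditioned form of the equation $\det M(q_*)=0$. If $q_*\neq0$, write $M_{11}(\pm q_*)=b\pm a$ and $M_{12}(\pm q_*)=m\pm m'$. Then
$$\det M(q_*)=|b|^2-|a|^2-|m|^2+|m'|^2+2\im\oIm(a\bar b-m'\bar m).$$
For all blocks considered below, $|a|\geq|q_*|/2\Lambda$ and $|m'|\leq|a|/10$. Define
\begin{equation}\label{eq:Theta}
\Theta(M)=b+\frac a{|a|}(\lambda_1+\im\lambda_2),\qquad\lambda_2=\frac{\oIm(m'\bar m)}{|a|},\qquad\lambda_1=\sqrt{|a|^2-|m'|^2+|m|^2-\lambda_2^2}.
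\end{equation}
Then $\Theta(M)=0$ implies $\det M(q_*)=0$. If $q_*=0$, define $\Theta(M)=M_{11}(0)$. Note that $\Theta(M)=M_{11}(q_*)$ whenever $M$ is diagonal.

\begin{definition}\label{def:red}
A \emph{$(\Lambda,\eps,\rho)$-reduction at $s$} consists of a center $c$, a field $B$, and an identity
$$UK_BV=D+Z+R$$
between real elements of $\A_\rho$, with the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item $\|R\|_\rho\leq\eps$, $\|U^{\pm1}\|_\rho,\|V^{\pm1}\|_\rho\leq\Lambda$, and $W(U)=W(V)=0$.
\item $D$ is a normal form at a slope $s_0$, with zero $k_0=k-\pi(s-s_0)^\perp$. We have $\pi|s-s_0|\leq\Lambda^{-20}$ and $|c-k_0|\leq3\Lambda^{-20}$. The data of $D$ satisfy $\|D\|_\rho,\|G\|_\rho,1/r\leq\Lambda$, and $|\kappa(p)|\geq|p-k_0|/\Lambda$ for $|p-k_0|\leq3r$.
\item $Z$ is a block operator with $\|Z\|_\rho\leq\Lambda^{-20}$, which only involves momenta within $\Lambda^{-19}$ of $\pm k_0$.
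\item $M=[D+Z]$ satisfies $\Theta(M)=0$.
\end{enumerate}
The reduction has \emph{load} $f\leq1$ if the bounds on $U^{\pm1}$, $V^{\pm1}$ and $\|Z\|_\rho$ hold with an extra factor $f$.
\end{definition}

By Definition \ref{def:normal}, $G$ annihilates, on both sides, the first component at momenta within $r$ of $\pm k_0$. So $GZ=ZG=0$, and
\begin{equation}\label{eq:inverse}
(D+Z)^{-1}=G+\Pi_{k_0,r}M^{-1}.
\end{equation}
Here $\Pi_{k_0,r}$ commutes with $M$, since it is the identity wherever $M$ is not diagonal.

\begin{lemma}\label{lem:initial}
There is a constant $\Lambda_0$ such that every $s\in S$ has a diagonal $(\Lambda_0,C\|v\|,\rho_0)$-reduction of load $\frac14$, with $B=B^0(s)$, $s_0=s$ and $Z=0$.
\end{lemma}

\begin{proof}
The matrix $K^0_B(k)$ has corank one, because its determinant has nonzero differential. After permuting rows and columns, its lower right $(\nu-1)\times(\nu-1)$ minor is nonzero near $\pm k$. Use this minor to eliminate the rest of the first row and column, and multiply the eliminating terms by a cutoff around $\pm k$. This gives real multipliers $U,V$, which have $W=0$ by \eqref{eq:W0}. Then $D=UK_B^0V$ is a normal form. Indeed, $\kappa$ is the determinant divided by the minor, $G=(1-\Pi_{k,r})D^{-1}$, and $W(D)=\nabla F^0(B)=s$. Take $R=U(K_B-K_B^0)V$. The bounds are uniform by the compactness of $S$.
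\end{proof}

\subsection{Zeros of the Block}

\begin{lemma}\label{lem:block}
For any reduction, $\Delta=\det M$ has the following properties.
\begin{enumerate}
\item $|\Delta(q)|\geq\Lambda^{-3}|q-q_*||q+q_*|$ wherever both $c+q$ and $c-q$ lie within $3r$ of $k_0$.
\item If $q_*\neq0$, the differential of $\Delta$ at $q_*$ is an orientation preserving isomorphism. If $q_*=0$, then $\Delta(0)=-|M_{12}(0)|^2$.
\item $M^{-1}$ is integrable, and $W(D+Z)=s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|q|\geq\Lambda^{-14}$ we have $M=[D]$, and (1) follows from (R2). For $|q|\leq\Lambda^{-14}$, use the complex coordinate $\xi=\ell(q)$, where $\ell=d\kappa(k_0)$. In this coordinate,
$$|M|\leq C\Lambda^{-13},\qquad dM=\diag(d\xi,-d\bar\xi)+O(\Lambda^{-12}),\qquad|d^2M|\leq C\Lambda^3.$$
With $\eta=\Lambda^{-10}$, the Hessian of $\Delta$ is therefore $-2|d\xi|^2+O(\eta)$. By \eqref{eq:mirror}, $\oRe\Delta$ is even and $\oIm\Delta$ is odd.

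If $q_*=0$, then $M_{11}(0)=0$, so $\Delta(0)=-|M_{12}(0)|^2$ and
$$\oRe\Delta\leq-|M_{12}(0)|^2-\tfrac12|\xi|^2.$$
This gives (1) and (2). It also shows that $M^{-1}=O(1/|\xi|)$ and that $\Delta$ does not wind around $0$.

If $q_*\neq0$, let $\xi_*=\ell(q_*)$ and $y=\xi/\xi_*$. Since $\Delta(q_*)=0$, we have $\Delta(0)=(1+O(\eta))|\xi_*|^2$. So $\oRe\Delta\leq-\frac12|\xi|^2$ for $|y|\geq4$. In \eqref{eq:Theta}, $a=(1+O(\eta))\xi_*$ and $m'=O(\eta)|\xi_*|$. It follows that
$$\lambda_1=(1+O(\eta))\sqrt{|\xi_*|^2+|m|^2},\qquad M_{11}(0)=-(1+O(\eta))\lambda_1\frac{\xi_*}{|\xi_*|},\qquad|M(0)|\leq C\lambda_1.$$
Moreover, $d\Delta(0)=2\im\oIm\big(\overline{M_{11}(0)}\,d\xi\big)+O(\eta\lambda_1)$. Taylor's formula now gives
$$\frac{\oRe\Delta}{|\xi_*|^2}=1-|y|^2+O(\eta),\qquad\frac{\oIm\Delta}{2\lambda_1|\xi_*|}=-\oIm y+O(\eta),$$
with both errors measured in $C^1(|y|\leq4)$. The map $y\mapsto(1-|y|^2,-\oIm y)$ has exactly two zeros, $\pm1$. Both are nondegenerate, and the map preserves orientation at $1$. These properties survive a small $C^1$ perturbation. As $2\lambda_1\geq|\xi_*|$ and $\Delta(\pm q_*)=0$, we obtain (1) and (2), and the integrability of $M^{-1}$.

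For the last claim, \eqref{eq:inverse} gives
$$W(D+Z)-W(D)=\frac{-\im}{(2\pi)^2}\int\frac{\nabla f}f\,dq,\qquad f=\frac\Delta{\det[D]}.$$
The function $f$ equals $1$ outside a small disk. If it has winding number $i_j$ around the point $q_j$, then integration along horizontal and vertical lines gives $-\im\int\nabla f/f=-2\pi\sum i_jq_j^\perp$. The numerator has winding $\pm1$ at $\pm q_*$, and the denominator has winding $\pm1$ at $\pm(k_0-c)$; either pair cancels if its points coincide. So the difference is $-\frac1\pi(k-k_0)^\perp=s-s_0$.
\end{proof}

\subsection{The Newton Step}

\begin{lemma}\label{lem:step}
There is $\alpha_1\in(0,\frac14)$ such that the following holds for small $\eps$. Let $t=\log(1/\eps)>1/\rho$. Take a $(\Lambda,\eps,\rho)$-reduction and a number $\delta$ with
$$\max(\eps^{\alpha_1},2|q_*|)\leq\delta\leq4\Lambda^{-20}.$$
Assume that the label of $c$, if there is one, has norm at most $t^2$. Assume also that among the $n'$ with $|n'|\leq t^2$, only $n'=0$ has $|\fr{n'}|\leq4\delta$, and only the label has $|\fr{n'}-2c|\leq4\delta$.

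Then there is a $\beta\in\R^2$ with $|\beta|\leq C\Lambda\eps$ such that
\begin{equation}\label{eq:tune}
\Theta\big([UK_{B+\beta}V]\big)=0.
\end{equation}
After changing $U^{\pm1}$, $V^{\pm1}$ and $Z$ by at most $\eps^{9/10}$ in norm, we obtain a $(\Lambda,\eps^{7/4},\rho-1/t)$-reduction with field $B+\beta$ and the same $D$ and $c$, provided that the load leaves room for these changes. Its block $M$ equals $[UK_{B+\beta}V]$ for $|q|\leq\delta$.
\end{lemma}

\begin{proof}
We first find $\beta$. Let $M_\beta=[UK_{B+\beta}V]$ with $|\beta|\leq\Lambda^{-20}$. Apply \eqref{eq:ward} with $A=D+Z+R$. At the momenta $\pm c+q$ with $|q|\leq|q_*|$, the operator $D$ acts on both sides as $\kappa=O(\Lambda^{-19})$. So for these $q$,
\begin{equation}\label{eq:dbeta}
\partial_{\beta_l}M_\beta(q)=-\im\diag(\ell_l,-\bar\ell_l)+O(\Lambda^{-15}).
\end{equation}
We also have the crude bound $\|\partial_\beta M_\beta\|_{C^1}\leq\Lambda^3$.

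Suppose that $q_*\neq0$. View $\Theta-b$ as a function of $|a|$, $m$, $a/|a|$ and $m'/|a|$. It is $C$-Lipschitz in the first two arguments and $C(|a|+|m|)$-Lipschitz in the last two. A variation $\dot M$ changes $a$ and $m'$ by at most $C|q_*|\|\dot M\|_{C^1}$, and $|q_*|\leq2\Lambda|a|$. So it changes $\Theta-b$ by at most
$$C|\dot m|+C\Lambda(|a|+|m|)\|\dot M\|_{C^1}.$$
This bound does not degenerate as $q_*\to0$. Since $|a|+|m|=O(\Lambda^{-17})$, the function $\Theta(M_\beta)+\im\ell(\beta)$ has Lipschitz constant $O(\Lambda^{-13})$, and $\Theta(M_0)=O(\eps)$. Both statements are immediate if $q_*=0$. As $|\ell^{-1}|\leq\Lambda$, the contraction principle gives the required $\beta$.

Now write $A=D+Z$, $R'=UK_{B+\beta}V-A$ and $\Pi=\Pi_{c,\delta}$. Then $\|R'\|_\rho\leq\Lambda^4\eps$. The operator
$$G'=G+(\Pi_{k_0,r}-\Pi)M^{-1}$$
satisfies $G'A=AG'=1-\Pi$. By Lemma \ref{lem:block}(1), $\|G'\|_\rho\leq\delta^{-C_1}$. In this bound the weight $e^{\rho|n|}$ of the label costs nothing, because the off-diagonal entries of $M^{-1}$ contain an off-diagonal entry of $Z$ as a factor. Set $X=R'G'$ and $Y=G'R'\Pi$. Then
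$$(1-X)(A+R')(1-Y)=A+\Pi R'\Pi-XR'-R'Y+X(A+R')Y.$$
By hypothesis, the harmonics of $\Pi R'\Pi$ with $|n'|\leq t^2$ form the block operator $\chi(q/\delta)^2[R']$. Add it to $Z$. Then (R4) holds by \eqref{eq:tune}. In $\A_{\rho-1/t}$, the other harmonics have total norm at most $e^{-t}\|\Pi R'\Pi\|_\rho$. Together with the three quadratic terms, they form the new $R$, whose norm is at most $\eps^2$ times an absolute power of $1/\delta$. Replace $U$ by $(1-X)U$ and $V$ by $V(1-Y)$, and use \eqref{eq:W0}. All the stated bounds hold if $\alpha_1$ is small enough.
\end{proof}

\subsection{Resolving a Resonance}

\begin{lemma}\label{lem:resolve}
There is $C_0\geq1$ with the following property. A resonant $(\Lambda,\eps,\rho)$-reduction with $q_*\neq0$ yields a diagonal $(\Lambda',\Lambda'\eps,\rho)$-reduction with $\Lambda'=|q_*|^{-C_0}$. The new reduction has load $\frac14$, the same field, $s_0=s$ and $Z=0$.
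\end{lemma}

\begin{proof}
Since $|q_*|\leq4\Lambda^{-20}$, powers of $\Lambda$ are bounded by powers of $1/|q_*|$. By \eqref{eq:Theta} and (R4),
$$|M_{22}(q_*)|=|b-a|\geq|a|\geq|q_*|/2\Lambda.$$
Let $\chi_*(q)=\chi\big((q-q_*)/|q_*|^2\big)$. On its support, $|M_{22}|\geq|q_*|/4\Lambda$. Define block operators by
$$X=\chi_*\begin{pmatrix}0&M_{12}/M_{22}\\0&0\end{pmatrix},\qquad Y=\chi_*\begin{pmatrix}0&0\\M_{21}/M_{22}&0\end{pmatrix}$$
near $q_*$, and by the symmetry \eqref{eq:mirror} near $-q_*$. They are real, and $X^2=Y^2=0$.

Let $D'=(1-X)(D+Z)(1-Y)$. Its block has determinant $\Delta$, and it equals $\diag(\Delta/M_{22},M_{22})$ for $|q-q_*|\leq|q_*|^2$. So conditions (i) and (ii) of Definition \ref{def:normal} hold with $r'=|q_*|^2/3$ and $\kappa'(c+q)=\Delta(q)/M_{22}(q)$, by Lemma \ref{lem:block}. That lemma also gives the lower bound on $\kappa'$ in (R2). The only singularities of $D'^{-1}$ are those of $1/\kappa'$ at $\pm k$. Hence $G'=(1-\Pi_{k,r'})D'^{-1}$ lies in $\A_\rho$, which is (iii). Condition (iv) follows from \eqref{eq:W0} and Lemma \ref{lem:block}(3).

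As in Lemma \ref{lem:step}, the norms of $X$, $Y$ and $G'$ are bounded by an absolute power of $1/|q_*|$. Replace $U$, $V$ and $R$ by $(1-X)U$, $V(1-Y)$ and $(1-X)R(1-Y)$.
\end{proof}

\subsection{The Iteration}
Set $\alpha=\alpha_1/(20C_0)$.

\begin{proposition}\label{prop:iterate}
Take a $(\Lambda,\eps,\rho)$-reduction at $s$ of load $\frac34$, with $\Lambda^{20}\leq\eps^{-\alpha}$ and with $\eps$ small in terms of $\rho,\gamma,\tau$. Put $\eps_j=\eps^{(3/2)^j}$ and $t_j=\log(1/\eps_j)$. If the reduction is resonant, assume that (1) below holds for $j=0$. Then it is the first of a sequence of $(\Lambda_j,\eps_j,\rho_j)$-reductions at $s$, with $\rho_j\geq\rho/2$ and $|B_{j+1}-B_j|\leq\eps_j^{9/10}$, such that:
\begin{enumerate}
\item If the $j$th reduction is resonant, then its label has norm at most $t_j^2$, and $|k-c|\leq2\eps_j^\alpha$.
\item Either $\Lambda_j=\Lambda$, or $\Lambda_j=|k-c'|^{-C_0}$ for a resonant center $c'$ whose label has norm at most $t_j^2$.
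\item If $s\notin\cM\cup\cL$, the sequence converges to a diagonal reduction with $R=0$, and $K_B$ factors at $s$ for the limiting field.
\item If $s\in\cM$, the sequence converges to a resonant reduction with $R=0$ and $c=k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In addition to (1) and (2), we maintain $\Lambda_j\leq\eps_j^{-C_0\alpha}$, and $\Lambda_j^{20}\leq\eps_j^{-\alpha}$ in the resonant case.

\textit{A diagonal step.} Let $\delta_j=\min(\eps_j^\alpha,\Lambda_j^{-20})\geq\eps_j^{\alpha_1}$. If no $n$ with $|n|\leq t_j^2$ has $|2k-\fr n|\leq4\delta_j$, apply Lemma \ref{lem:step} with $\delta=\delta_j$. Its remaining hypothesis follows from \eqref{eq:dioph}, since $\eps_j^\alpha$ is much smaller than $\gamma(2t_j^2)^{-\tau}$.

\textit{Entering a resonance.} Suppose that there is such an $n$. It is nonzero because $|2k|\geq6/\Lambda_j$. We claim that $\Lambda_j^{20}\leq\eps_j^{-\alpha}$. This is clear if $\Lambda_j=\Lambda$. Otherwise $\Lambda_j=|k-c'|^{-C_0}$, where $c'$ has a label $n'$. Then $4\delta_j<2|k-c'|=|2k-\fr{n'}|$. So $n\neq n'$, and
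$$\gamma(2t_j^2)^{-\tau}\leq|\fr{n-n'}|\leq4|k-c'|.$$
Thus $\Lambda_j$ is bounded by a power of $t_j$, which proves the claim. Now move the center to the point $c$ with $2c=\fr n$ and $|k-c|\leq2\eps_j^\alpha$. Condition (R4) still holds, because the block is diagonal. Continue with a resonant step.

\textit{A resonant step.} Apply Lemma \ref{lem:step} with $\delta=4\eps_j^\alpha$. Its hypothesis on the frequencies again follows from \eqref{eq:dioph}. If $|k-c|\leq2\eps_{j+1}^\alpha$, keep the center. Otherwise apply Lemma \ref{lem:resolve}. This gives $\Lambda_{j+1}\leq\eps_{j+1}^{-C_0\alpha}$ and an error of at most $\Lambda_{j+1}\eps_j^{7/4}\leq\eps_{j+1}$.

Between two applications of Lemma \ref{lem:resolve}, the changes in $U^{\pm1}$, $V^{\pm1}$ and $Z$ sum to less than $\Lambda_j^{-20}/4$. So the load increases by less than $\frac14$, and the iteration never stops.

A resonant center with $c\neq k$ is resolved after finitely many steps. Suppose that $s\notin\cM$ and that resonances are entered infinitely often. Then infinitely many $n$ satisfy $|2k-\fr n|\leq4e^{-\alpha\sqrt{|n|}}$, so $s\in\cL$. In case (3), therefore, all steps are eventually diagonal, and the reductions converge in $\A_{\rho/2}$. In the limit, $D+Z$ is a normal form at $s$: this follows from Lemma \ref{lem:block}, and from \eqref{eq:inverse} with the singularity cut out at any small radius.

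If $2k=\fr n$, then once $t_j^2\geq|n|$, the next resonance to be entered is $n$, by \eqref{eq:dioph}. It is never resolved. This gives (4).
\end{proof}

Fix a small $\eps$ with $\Lambda_0^{20}\leq\eps^{-\alpha}$, and choose the threshold for $\|v\|$ so that the error in Lemma \ref{lem:initial} is at most $\eps$. Applying Proposition \ref{prop:iterate} to that reduction gives the \textit{main sequence} at $s$. All its terms, and its limit in cases (3) and (4), have $s_0=s$ and load $\frac12$. Part (3) proves Proposition \ref{prop:factor}.

\section{Analysis of the Surface Tension}
It remains to prove Theorems \ref{thm:smooth} and \ref{thm:MA}. For $s\in\cM\cap S$, consider the limit of the main sequence. If $M_{12}(0)\neq0$, then $\Delta$ has no zeros, by Lemma \ref{lem:block}. By \eqref{eq:inverse}, $K_B$ is then invertible in the algebra, and $W(K_B)=s$. So $s$ is smooth. If $M_{12}(0)=0$, then $M(0)=0$, and we call the limit a \textit{closed gap}.

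\subsection{Moving the Slope}
We compare nearby slopes by restarting the iteration. Take a reduction at $s$ with $s_0=s$ and load $\frac12$ that is diagonal or is a closed gap. Let $k'=k+\pi(s'-s)^\perp$ with $|k'-k|\leq\Lambda^{-100}$. In the diagonal case, move the center to $k'$. For a closed gap, keep the center.

Relative to the new slope $s'$, the value $\zeta=\Theta(M)$ is $O(\Lambda|k'-k|)$. Subtract the multiplier $\zeta\,\chi\big(2\Lambda^{19}(p-k)\big)E$ and its complex conjugate operator from $Z$, and add them to $R$. This restores (R4). We obtain a
\begin{equation}\label{eq:shift}
\big(\Lambda,\ \eps+\Lambda^{78}|k'-k|,\ \rho\big)\text{-reduction at }s'
\end{equation}
of load $\frac34$, with the same $B$, $U$ and $V$.

Consider the admissible sequence that defines $F$. For almost every $s'$, the distance $\dist(Lk',\pi\Z^2)$ is bounded below along a subsequence. Indeed, by the Riemann--Lebesgue lemma, $\sin^2(Lk'_1)$ cannot tend to zero on a set of positive measure. Lemma \ref{lem:torus} and convexity then show that, for almost every $s'$,
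\begin{equation}\label{eq:subgrad}
K_{B'}\text{ factors at }s'\quad\Longrightarrow\quad B'\in\partial\sigma(s').
\end{equation}

\begin{lemma}\label{lem:holder}
Take a reduction as above, with $\rho\geq\rho_0/2$, error at most $\varrho$, and $\Lambda\leq\varrho^{-\alpha/100}$. Let $\varrho$ be smaller than a constant, which for a closed gap may depend on its label. Then $\partial\sigma(s')$ lies within $\varrho^{1/2}$ of $B$ whenever $|s'-s|<\varrho$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:iterate} to \eqref{eq:shift}, with $\eps=\varrho^{3/4}$. For almost every $s'$ it produces a factorization whose field is within $2\eps^{9/10}\leq\varrho^{1/2}$ of $B$. By \eqref{eq:subgrad}, the convex function $\sigma(s')-B\cdot s'$ is $\varrho^{1/2}$-Lipschitz on the disk.
\end{proof}

\subsection{Proof of Theorem \ref{thm:MA}}
We consider three kinds of slopes $s\in S$.

\subsubsection*{Case 1: $s\notin\cM\cup\cL$}
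Apply \eqref{eq:shift} to the limit of the main sequence, and iterate with $\eps=\Lambda^{78}|k'-k|$. The ratios $|2k-\fr n|/e^{-|n|^{1/3}}$ are bounded below. For $|n|\leq\log^2(1/\eps)$, the denominators are much larger than $\eps^\alpha$. So the first step is diagonal when $s'$ is close to $s$. By \eqref{eq:ward}, equation \eqref{eq:tune} for this step reads
$$\ell(k'-k)-\im\ell(\beta)=O(|k'-k|^2),$$
where $\ell$ is now the differential of $M_{11}$ at $0$ in the limit of the main sequence. The later steps move the field by $O(\eps^{27/20})$. By \eqref{eq:subgrad}, for almost every $s'$ near $s$,
$$\nabla\sigma(s')=B+\mathsf H(s'-s)+O(|s'-s|^{4/3}),\qquad\mathsf Hu=\ell^{-1}\big(-\im\,\ell(\pi u^\perp)\big).$$
By convexity, the same holds for every subgradient at every $s'$ near $s$. Clearly $\det\mathsf H=\pi^2$.

So $\sigma$ is twice differentiable at $s$, and its Monge--Amp\`ere measure has density $\pi^2$ there. The singular part of a measure is carried by the points where its density is infinite. Hence the Monge--Amp\`ere measure equals $\pi^2\,ds$ on $S\setminus(\cM\cup\cL)$.

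\subsubsection*{Case 2: $s\in\cL$}
Let $n$ be large, let $\varrho_n=e^{-|n|^{1/3}}$, and suppose that $|2k-\fr n|\leq\varrho_n$. Take the first term of the main sequence with $\eps_j\leq\varrho_n$. Then $t_j\leq\frac32|n|^{1/3}$, so $t_j^2<|n|$. By \eqref{eq:dioph}, every $n'$ with $|n'|\leq t_j^2$ satisfies
$$|2k-\fr{n'}|\geq\tfrac12\gamma(2|n|)^{-\tau}.$$
By parts (1) and (2) of Proposition \ref{prop:iterate}, this term is diagonal and $\Lambda_j$ is at most a power of $|n|$. So Lemma \ref{lem:holder} applies with $\varrho=\varrho_n$, once $|n|$ exceeds a bound that is uniform in $s$.

It follows that $\partial\sigma$ maps $\{s\in S:|2\pi s^\perp-\fr n|\leq\varrho_n\}$ into a bounded number of disks of radius $\varrho_n^{1/2}$. Since $\sum_n\varrho_n<\infty$, the set $\partial\sigma(\cL\cap S)$ has area zero. Also, $\partial\sigma(s)$ is a single point for each $s\in\cL\cap S$.

\subsubsection*{Case 3: $s\in\cM$}
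If $s$ is not smooth, then the main sequence ends in a closed gap. Lemma \ref{lem:holder} applies for all small $\varrho$, so $\partial\sigma(s)$ is a single point.

Together with Lemma \ref{lem:open}, the three cases prove Theorem \ref{thm:MA}. They also show that every smooth slope in $S$ lies in $\cM$. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
The first statement has just been proved. The set $\cM$ is countable. By Lemma \ref{lem:open} and Baire's theorem, it is therefore enough to show that a closed gap can be opened by an arbitrarily small change of $v$.

Replace $v$ by $v+\lambda u$, where the $u_e$ are real trigonometric polynomials, and let $\dot K$ be the derivative of $K_B$ in $\lambda$ at $0$. Put $Q=[U\dot KV](0)$. With $\psi$ and $\psi^*$ as in \eqref{eq:psi}, the entry $Q_{11}$ is the spatial mean of $\psi^*\cdot\dot K\psi$. The entry $Q_{12}$ is the spatial mean of $e^{-\im n\cdot\theta}\psi^*\cdot\dot K\bar\psi$, where $2k=\fr n$. Thus
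$$Q_{11}=\sum_e\int_{\T^d}u_eJ_e,\qquad Q_{12}=\sum_e\int_{\T^d}u_eJ_e',$$
for continuous functions $J_e$ and $J'_e$ that satisfy $|J_e|=|J'_e|$ everywhere. The constant functions $u_e=\beta\cdot\mu_e$ give a change of field. So by \eqref{eq:dbeta}, some $J_e$ is not identically zero. Let that $u_e$ be a Fej\'er kernel concentrated at a point where $J_e\neq0$, and let the others vanish. Then $|Q_{12}|>\frac12|Q_{11}|$.

Let $L_1(\beta)$ and $L_2(\beta)$ be the $(1,1)$ and $(1,2)$ entries of $[U(\beta\cdot\partial_BK_B)V](0)$. By \eqref{eq:dbeta}, $L_1$ is invertible and $|L_2L_1^{-1}|\leq\frac12$.

For small $\lambda$, the closed gap is a reduction for the new weights, with error $\eps=O(|\lambda|)$. Apply Proposition \ref{prop:iterate} to it. The center stays at $k$. By \eqref{eq:tune}, the first step chooses $\beta=-\lambda L_1^{-1}Q_{11}+O(\lambda^2)$. The later steps change the block by $O(|\lambda|^{27/20})$. So in the limit,
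$$M_{12}(0)=\lambda\big(Q_{12}-L_2L_1^{-1}Q_{11}\big)+o(\lambda).$$
This is nonzero for small $\lambda\neq0$. As shown at the start of this section, $s$ is then smooth for $v+\lambda u$. \qed

\end{document}
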